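\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ex}{\operatorname{ex}}

\title{Hamiltonicity of mildly pseudorandom regular graphs\\ of constant degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a $d$-regular graph with second eigenvalue at most $(1-\delta)d$ is Hamiltonian whenever $d\ge C\delta^{-5}\log^3(2/\delta)$. This bound does not involve the number $n$ of vertices, so it confirms a folklore conjecture that Brada\v{c} and Janzer, and then M\"uyesser, had established for degrees polylogarithmic in $n$. We need no assumption on the least eigenvalue, and edge expansion may replace the spectral gap.

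The main new ingredient is a Hamilton router with linearly many terminals that can be found in an expander of bounded degree. We build it recursively from sparse subgraphs with exponentially many perfect matchings, using the Sauer--Shelah lemma.
\end{abstract}

\section{Introduction}

Let $G$ be a $d$-regular graph on $n$ vertices with adjacency eigenvalues $d=\lambda_1\ge\dots\ge\lambda_n$. It is called an $(n,d,\lambda)$-graph if $\max\{\lambda_2,-\lambda_n\}\le\lambda$. Krivelevich and Sudakov~\cite{KS} conjectured that such a graph is Hamiltonian once $d/\lambda$ exceeds an absolute constant, and this was proved by Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS}. Their argument uses that small vertex sets expand by a large factor, which can fail when $\lambda$ is close to $d$. Nevertheless, any fixed gap has been expected to suffice. The following statement is recorded in~\cite{M}.

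\begin{conjecture}[Folklore]\label{conj}
Fix $0<\delta<1$. If $d$ is large enough in terms of $\delta$ alone, then all $(n,d,\lambda)$-graphs with $\lambda\le(1-\delta)d$ are Hamiltonian.
\end{conjecture}

Brada\v{c} and Janzer~\cite{BJ} obtained this conclusion for large $n$ and $d\ge(\delta^{-1}\log n)^{10^9}$. The best bound we know of is due to M\"uyesser~\cite{M}.

\begin{theorem}[M\"uyesser]\label{thm:M}
For some absolute constant $C$, the conditions $\lambda\le(1-\delta)d$ and $d\ge C\delta^{-6}(\log n)^3$ force an $(n,d,\lambda)$-graph to be Hamiltonian.
\end{theorem}

We prove Conjecture~\ref{conj} with a polynomial dependence on $\delta$, assuming only a one-sided gap.

\begin{theorem}\label{thm:spectral}
There is an absolute constant $C$ such that, for every $0<\delta<1$, every $d$-regular graph with $\lambda_2\le(1-\delta)d$ and $d\ge C\delta^{-5}\log^3(2/\delta)$ is Hamiltonian.
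\end{theorem}

The hypothesis of Theorem~\ref{thm:M} forces $1/\delta\le n$, so Theorem~\ref{thm:spectral} improves on it throughout its range. We in fact prove a combinatorial statement. For a graph $H$, let $|H|$ be its number of vertices and let $\partial_H(Z)$ be the number of edges leaving a set $Z$. We say that $H$ \emph{has expansion $h$} if $\partial_H(Z)\ge h|Z|$ whenever $|Z|\le|H|/2$. A $d$-regular graph is a \emph{$\gamma$-expander} if it has expansion $\gamma d$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every $0<\gamma\le1$, every $d$-regular $\gamma$-expander with $d\ge C\gamma^{-5}\log^3(2/\gamma)$ is Hamiltonian.
\end{theorem}

Theorem~\ref{thm:spectral} follows, as a $d$-regular graph has expansion $(d-\lambda_2)/2$; see~\cite{HLW}. The earlier results on sparse $\gamma$-expanders assume that the graph is bipartite~\cite{BJ} or far from bipartite~\cite{BJ,M}. Brada\v{c} and Janzer could dispense with this assumption when $d\ge n^{1-\eta}$ for a small constant $\eta$. Theorem~\ref{thm:main} removes it at every density. Edge expansion cannot be weakened to vertex expansion, by a construction of Li and Tang~\cite{LT}.

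We do not determine the best exponent of $\gamma$, which lies between $1$ and $5$. For the lower bound, let $4\mid d$, delete a matching of $d/4$ edges from each of two copies of $K_{d+1}$, and join a new vertex to the $d$ endpoints. Every cut has at least $d/2$ edges, so this is a $d$-regular $\frac1{3d}$-expander with a cut vertex. The question from~\cite{M} of whether $\lambda\le d-2$ implies Hamiltonicity also remains open.

\medskip
\noindent\textbf{Remarks on the proof and on earlier ideas.}
Our overall plan is that of~\cite{M}. We embed a Hamilton router in a small random reservoir, split the other vertices into layers, and join consecutive layers by perfect matchings. The router closes the resulting paths into one cycle. Hamilton routers were introduced by Bowtell, Montgomery, M\"uyesser and Pokrovskiy~\cite{BMMP}, as a simplification of the sorting network method~\cite{HT,HMMP}.

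If $d$ is bounded, we can afford only boundedly many layers, so the router must have $\Omega(n)$ terminals. The routers in~\cite{BMMP,M} use about one comparator per terminal. A comparator contains a cycle, so in a graph of logarithmic girth these routers are too small. We replace almost all comparators by \emph{selectors}, which make many binary choices at once. A selector takes a router of order $x$ to one of order $x+\Omega(x/\log(n/x))$. Attaching it needs only disjoint paths between two sets, with no control over which vertex is joined to which. The total cost is dominated by the last few steps, much as in the recursive construction of linear-size superconcentrators~\cite{Pip}.

We also need random subsets to inherit expansion. The sampling results in~\cite{FHMV,M,CHS} require the degree to grow with $n$. We avoid this by applying the local lemma to events indexed by connected sets, as Bilu and Linial~\cite{BL} did for $2$-lifts, and we reduce the number of events with the fingerprint method of Kleitman and Winston~\cite{KW} and Sapozhenko~\cite{Sap}.

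\medskip
\noindent\textbf{Notation.} We write $d_H(v,Z)$ for the number of neighbours of $v$ in $Z$, and $a\pm b$ for a number in $[a-b,a+b]$. Logarithms are natural, and implied constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute. If $|A|=|B|$, a \emph{linkage} from $A$ to $B$ is a set of $|A|$ vertex-disjoint paths, each starting in $A$ and ending in $B$. We fix $c_0:=10^{-5}$.

\section{Subsampling expanders of bounded degree}

Fix $d\ge2$ and a finite collection of independent random variables. Call a finite family of events \emph{tame} if each event can be given a positive integer \emph{size} so that the following holds. An event of size $f$ is determined by at most $d^{10}f$ variables and has probability at most $d^{-40f}$, and each variable is used by at most $d^{8f}$ events of size $f$.

\begin{lemma}\label{lem:lll}
Given at most $d^2$ tame families, with positive probability none of their events occurs.
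\end{lemma}

\begin{proof}
Put $x(\mathcal B)=d^{-30f}$ for each event $\mathcal B$ of size $f$. The sum of $x$ over the events using a given variable is at most $\sum_f d^{-20f}\le2d^{-20}$. If $\mathcal B$ has size $f$, the product of $1-x(\mathcal B')$ over the events $\mathcal B'$ sharing a variable with $\mathcal B$ is therefore at least $\exp(-4d^{-10}f)\ge d^{-10f}$. So the general local lemma~\cite[Lemma~5.1.1]{AS} applies.
\end{proof}

Besides the usual Chernoff bounds, we use two estimates from~\cite[Chapter~2]{JLR}. A binomial variable with mean at most $x/7$ is at least $x$ with probability at most $e^{-x}$. By Janson's inequality, if each vertex of a graph of maximum degree at most $d$ is kept independently with probability $p$, and the number of surviving edges has mean $\mu$, then this number is at most $\mu/2$ with probability at most $\exp(-\mu/(8+16pd))$.

\begin{lemma}[Inheritance of expansion]\label{lem:sample}
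There is an absolute constant $K$ for which the following holds. Let $0<\gamma\le1$, and let $\Gamma$ be a graph with all degrees in $[d/3,d]$ and with expansion $\gamma d/4$. Put each vertex in $Q$ independently with probability $p$, where $D:=pd\ge K\gamma^{-2}\log d$. Then there is a tame family such that, if none of its events occurs, $\Gamma[Q]$ has expansion $c_0\gamma D$.
\end{lemma}

\begin{proof}
Let $r=\lceil1/(c_0\gamma)\rceil$ and $\sigma=10r/D\le1$. For $F\subseteq V(\Gamma)$, let $\widehat F$ be the set of vertices with at least $r$ neighbours in $F$. Call a non-empty set $F$ \emph{linked} if it is connected in $\Gamma^3$, the graph joining vertices at distance at most $3$. Write $\partial$ for $\partial_{\Gamma[Q]}$.

\smallskip
\emph{The events.} For each vertex $v$, include the event $d_\Gamma(v,Q)\notin[0.3D,1.1D]$, with size $1$. By Chernoff's bound it has probability at most $d^{-40}$. For each linked set $F$, include an event $\mathcal B_F$ of size $f=|F|$, defined as follows. Let $M$ be the smaller of $\widehat F$ and its complement, and let $\tau=f/(16\sigma)$.
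\begin{itemize}[nosep]
\item If $p|M|\le\tau/8$, then $\mathcal B_F$ is the event that $|M\cap Q|\ge\tau$.
\item Otherwise, $\mathcal B_F$ is the event that $|M\cap Q|\ge8p|M|$ or $\partial(M\cap Q)\le\gamma Dp|M|/8$.
\end{itemize}
We have $\E\,\partial(M\cap Q)=p^2\partial_\Gamma(M)\ge\gamma Dp|M|/4$. The two estimates above show that $\mathcal B_F$ has probability at most $2e^{-\Omega(\gamma\tau)}$. As $\gamma\tau=\Omega(\gamma^2Df)$, this is at most $d^{-40f}$.

If $M=\widehat F$, then $\mathcal B_F$ is determined by the vertices within distance $2$ of $F$. Otherwise $|\Gamma|\le2|\widehat F|\le2df$. Since $\Gamma^3$ has maximum degree at most $d^3$, each vertex lies in at most $(ed^3)^{f-1}$ linked sets of size $f$. So $\mathcal B_F$ uses at most $2d^2f$ vertices, and each vertex is used by at most $(2d^2+2df)(ed^3)^{f-1}$ of the events $\mathcal B_F$ of size $f$. The family is therefore tame.

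\smallskip
\emph{The deduction.} Fix an outcome $Q$ avoiding all these events. Suppose that some $Z\subseteq Q$ has $|Z|\le|Q|/2$ and $\partial(Z)<c_0\gamma D|Z|$. Choose $F\subseteq Z$ by keeping each vertex independently with probability $\sigma$, and let $Z'=\widehat F\cap Q$.

By Markov's inequality, a vertex $v\in Q\setminus Z$ lies in $Z'$ with probability at most $10d_\Gamma(v,Z)/D$. These probabilities sum to at most $10c_0\gamma|Z|$. A vertex of $Z$ with fewer than $D/5$ neighbours in $Z$ has at least $D/10$ in $Q\setminus Z$, so there are at most $10c_0\gamma|Z|$ such vertices. Every other vertex of $Z$ expects at least $2r$ neighbours in $F$. By Chebyshev's inequality, it lies outside $Z'$ with probability at most $2/r\le2c_0\gamma$. Hence $\E|Z\triangle Z'|\le22c_0\gamma|Z|$, and we can fix $F$ with $|Z\triangle Z'|\le66c_0\gamma|Z|$ and $|F|\le3\sigma|Z|$. It follows that $Z'\neq\varnothing$ and
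\[
\partial(Z')\le75c_0\gamma D|Z'|,\qquad|F|\le4\sigma|Z'|,\qquad|Q\setminus Z'|\ge|Z'|/2.
\]

Let $F_1,F_2,\dots$ be the components of $F$ in $\Gamma^3$, and let $Z_i=\widehat F_i\cap Q$. The sets $Z_i$ partition $Z'$, and no edge joins two of them. Thus
\[
\sum_i\left(\frac{\partial(Z_i)}{75c_0\gamma D}+\frac{|F_i|}{4\sigma}\right)\le2\sum_i|Z_i|,
\]
and some $i$ satisfies $\partial(Z_i)\le150c_0\gamma D|Z_i|$ and $|F_i|\le8\sigma|Z_i|$. Take $M$ and $\tau$ as in the definition of $\mathcal B_{F_i}$. Then $|M\cap Q|\ge|Z_i|/2\ge\tau$. Since $\mathcal B_{F_i}$ does not occur, we are in the second case of its definition, with $8p|M|>|Z_i|/2$ and
\[
\partial(Z_i)=\partial(M\cap Q)>\gamma Dp|M|/8>\gamma D|Z_i|/128.
\]
This is a contradiction, as $150c_0<1/128$.
\end{proof}

The next estimate will control the edges inside the two parts of a maximum cut. We use Freedman's inequality~\cite{Fr}: a martingale with increments bounded by $L$ and total conditional variance at most $\sigma^2$ deviates from its mean by $\lambda$ with probability at most $2\exp(-\lambda^2/(2\sigma^2+2L\lambda/3))$.

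\begin{lemma}\label{lem:edges}
Let $J$ have maximum degree at most $d$ and at most $m$ edges. Let $0<p\le1/2$ and $0<\theta\le1$. Independently put each vertex in $U$ with probability $p$, in $V$ with probability $p$, and otherwise in neither. The probability that $d_J(v,U)\le2pd$ for all $v$ and yet $|e_J(U,V)-2p^2e(J)|>\theta p^2m$ is at most $4\exp(-\Omega(\theta^2pm/d))$.
\end{lemma}

\begin{proof}
Reveal $U$ one vertex at a time. The variable $\partial_J(U)$ has mean $2p(1-p)e(J)$, and the status of $v$ changes it by at most $d_J(v)$. Its martingale has increments at most $d$ and total conditional variance at most $\sum_vp\,d_J(v)^2\le2pdm$. So $\partial_J(U)$ is within $\theta pm/4$ of its mean, except with probability $2\exp(-\Omega(\theta^2pm/d))$.

Condition on such a set $U$ with all $d_J(v,U)\le2pd$. Now $e_J(U,V)$ is a sum of independent variables in $[0,2pd]$, with mean $\frac p{1-p}\partial_J(U)=2p^2e(J)\pm\theta p^2m/2$ and variance at most $6p^3dm$. Apply Freedman's inequality again, with $\lambda=\theta p^2m/2$.
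\end{proof}

\section{Making connections between sets}

We first recall how to restore expansion after deleting vertices. This argument is standard, and appears within the proof of the connecting lemma in~\cite{M}.

\begin{lemma}\label{lem:prune}
Let $0<\beta\le1$, and let $H$ have maximum degree at most $\Delta$ and expansion $6\beta\Delta$. For every $W\subseteq V(H)$ with $|W|\le\beta|H|/4$, there is $R\subseteq V(H)\setminus W$ such that $|V(H)\setminus R|\le2|W|/\beta$ and $H[R]$ has expansion $\beta\Delta$.
\end{lemma}

\begin{proof}
Take a largest $Z\subseteq V(H)\setminus W$ with $|Z|\le3|H|/4$ and $\partial_{H-W}(Z)\le\beta\Delta|Z|$. Since $\partial_H(Z)\ge2\beta\Delta|Z|$, at least $\beta\Delta|Z|$ edges join $Z$ to $W$. Hence $|Z|\le|W|/\beta\le|H|/4$. Let $R=V(H)\setminus(W\cup Z)$. A set violating the required expansion of $H[R]$ could be added to $Z$, contrary to maximality.
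\end{proof}

Our connecting lemma joins two sets without prescribing the pairs. What matters is that the average path length is logarithmic in $n/s$, where $s$ is the number of paths. We obtain this from flow duality, in the spirit of Leighton and Rao~\cite{LR}.

\begin{lemma}[Connecting lemma]\label{lem:link}
Let $0<\beta\le1$, and let $A,B,R$ be disjoint vertex sets in a graph $\Gamma$ on at most $n$ vertices, with $|A|=|B|=s\ge1$. Suppose that $\Gamma[R]$ has maximum degree at most $\Delta$ and expansion $\beta\Delta$. Suppose also that each vertex of $A\cup B$ has at least $\Delta/10$ neighbours in $R$, and each vertex of $R$ has at most $\beta\Delta/40$ neighbours in $A\cup B$. Then there is a linkage from $A$ to $B$ with all interior vertices in $R$ and with $O(s\beta^{-1}\log(2n/s))$ vertices in total.
\end{lemma}

\begin{proof}
Let each vertex of $A$ spread one unit evenly over its neighbours in $R$, and let $a(v)$ be the amount received by $v$. Define $b(v)$ from $B$ in the same way. Both functions sum to $s$ and are bounded by $\beta/4$. We seek a flow in $\Gamma[R]$ with supplies $a$ and demands $b$ that uses each edge at most $1/(2\Delta)$ in each direction. Its \emph{cost}, the sum of the flow over all edges, should be $O(s\beta^{-1}\log(2n/s))$.

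Such a flow extends to a flow of value $s$ from $A$ to $B$. At most $\beta/4+1/2\le1$ passes through each vertex of $R$, and these amounts sum to $s$ plus the cost. The integrality of minimum-cost flows with unit vertex capacities then gives the linkage.

By linear programming duality, it suffices to bound
\[
\Phi(\pi)=\sum_{v\in R}(a(v)-b(v))\pi(v)-\frac1{2\Delta}\sum_{uv\in E(\Gamma[R])}\big(|\pi(u)-\pi(v)|-1\big)_+
\]
by $O(s\beta^{-1}\log(2n/s))$ for all $\pi\colon R\to\mathbb R$. Adding a constant, we may assume that the positive part $\pi^+$ and the negative part $\pi^-$ are each supported on at most half of $R$. We have $\Phi(\pi)\le\Psi(a,\pi^+)+\Psi(b,\pi^-)$, where
\[
\Psi(c,g)=\sum_vc(v)g(v)-\frac1{2\Delta}\sum_{uv}\big(|g(u)-g(v)|-1\big)_+.
\]

Let $(c,g)$ be either of these two pairs. For $h\ge0$, put $g_h=(g-h)_+$, $m(h)=\sum_vg_h(v)$ and $N(h)=|\{v:g(v)>h\}|$. Integrating the expansion inequality over the level sets of $g_h$ gives $\sum_{uv}|g_h(u)-g_h(v)|\ge\beta\Delta\,m(h)$. At most $\Delta N(h)$ terms of this sum are non-zero. Also $\sum_vc(v)g(v)\le sh+\beta m(h)/4$. Therefore
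\[
\Psi(c,g)\le sh+\frac\beta4m(h)-\frac{\beta m(h)-N(h)}2\le sh+\frac{N(h)}2-N(h+4/\beta),
\]
where we used $m(h)\ge(4/\beta)N(h+4/\beta)$. Take $h=4j/\beta$ for the least integer $j\ge0$ such that $N(h)\le s$ or $N(h+4/\beta)\ge N(h)/2$. Then $j\le\log_2(2n/s)$ and $\Psi(c,g)\le4sj/\beta+s/2$, as required.
\end{proof}

\section{Hamilton routers of linear order}

\begin{defn}[\cite{BMMP}]
Let $A,B$ be disjoint vertex sets of the same size in a graph $S$. Then $S$ is an \emph{$(A,B)$-router} if, for every bijection $\phi\colon B\to A$, some linkage from $A$ to $B$ covers $V(S)$ and forms a single cycle together with the pairs $b\phi(b)$, $b\in B$. We call $A$ the \emph{inputs}, $B$ the \emph{exits}, and $|A|$ the \emph{order} of $S$.
\end{defn}

Thus a graph is Hamiltonian if it contains an $(A,B)$-router $S$ and a linkage from $B$ to $A$ whose interior vertices are exactly the vertices outside $S$.

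\subsection{Growing a router with selectors}

\begin{defn}
A \emph{selector} of \emph{width} $w$ and \emph{rank} $u$ is a graph $F$ with a set $I$ of $w$ \emph{inputs}, a set $O$ of $w$ \emph{outputs}, distinct \emph{exits} $b_1,\dots,b_u\in O\setminus I$, and pairwise disjoint two-element sets $P_1,\dots,P_u\subseteq I$, satisfying the following. For every choice of $a_1\in P_1,\dots,a_u\in P_u$, some linkage from $I$ to $O$ covers $V(F)$ and joins $a_j$ to $b_j$ for all $j$.
\end{defn}

The sets $I$ and $O$ may intersect, so a single vertex is a selector of width $1$ and rank $0$. Width and rank add under disjoint unions. We can lower the rank by treating some exits as ordinary outputs.

\begin{lemma}\label{lem:extend}
Let $S$ be an $(A,B)$-router, and let $F$ be a selector, disjoint from $S$, with inputs $I$, outputs $O$ and set of exits $U$. Add a linkage from $O\setminus U$ to a set $A'\subseteq A$, with interior disjoint from $S$ and $F$. The resulting graph is an $(I\cup(A\setminus A'),\,B\cup U)$-router.
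\end{lemma}

\begin{proof}
Let $\phi\colon B\cup U\to I\cup(A\setminus A')$ be a bijection. We choose the vertices $a_j\in P_j$ one at a time. Let $J\neq\varnothing$ be the set of undecided indices. The sets $P_j$ with $j\in J$ contain $2|J|$ vertices, so we can pick $j\in J$ and $a_j\in P_j$ with $a_j\notin\{\phi(b_i):i\in J\}$. Remove $j$ from $J$ and repeat.

Take a linkage covering $F$ that realises these choices. Form a digraph from this linkage, the linkage to $A'$, and the arcs $b\to\phi(b)$. Its components are directed paths from $B$ to $A$ and possibly some directed cycles. A cycle avoids $A\cup B$, so it alternates between paths from $a_j$ to $b_j$ and arcs from $b_i$ to $\phi(b_i)$. Among the indices on the cycle, let $j$ be the one decided first. Then $a_j=\phi(b_i)$ for an index $i$ that was undecided when $a_j$ was chosen, which is impossible.

So the digraph is a linkage from $B$ to $A$, and it defines a bijection $\phi'\colon B\to A$. The linkage in $S$ corresponding to $\phi'$ closes it into a single cycle.
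\end{proof}

\subsection{Comparators}

We start the recursion with the following gadget, a variant of the comparator in~\cite{M}.

\begin{lemma}\label{lem:comp}
Take a cycle of length $2m\ge4$ with vertices $v_i$, $i\in\mathbb Z_{2m}$, in order. For $2\le i\le m-1$, join $v_i$ to $v_{-i}$ by a path, these paths being disjoint and having new interior vertices. The resulting \emph{comparator} is a $(\{v_1,v_{-1}\},\{v_0,v_m\})$-router. It is also a selector with inputs $v_1,v_{-1}$, outputs $v_0,v_m$ and exit $v_0$.
\end{lemma}

\begin{proof}
The edge $v_{-1}v_0$ and the path $v_1v_2\cdots v_{-2}v_{-3}\cdots v_3v_4\cdots$, which traverses the added paths in order and ends at $v_m$, cover the comparator. Reflecting gives a cover that joins $v_1$ to $v_0$ and $v_{-1}$ to $v_m$. Both claims follow.
\end{proof}

\subsection{Finding selectors}

To find selectors we need no expansion, only the following three results.
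\begin{itemize}
\item (Pyber, R\"odl and Szemer\'edi~\cite{PRS}.) For each $r$ there is $K_r$ such that every graph with maximum degree at most $\Delta$, where $\Delta\ge2$, and average degree at least $K_r\log\Delta$ has an $r$-regular subgraph.
\item (Egorychev~\cite{Eg} and Falikman~\cite{Fa}.) A $3$-regular bipartite graph with $z$ vertices on each side has at least $3^zz!/z^z\ge(3/e)^z$ perfect matchings.
\item (Sauer~\cite{Sau} and Shelah~\cite{Sh}.) If a family $\mathcal F$ of subsets of an $N$-set has more than $\sum_{i\le s}\binom Ni$ members, then some set $E$ with $|E|>s$ is \emph{shattered}, meaning that every subset of $E$ is the intersection of $E$ with a member of $\mathcal F$.
\end{itemize}

\begin{lemma}\label{lem:selector}
There is an absolute constant $K$ for which the following holds. Let $\Gamma$ be a bipartite graph with at most $n$ vertices, maximum degree at most $d$ and average degree at least $K\log d$, where $d\ge2$. Let $1\le u\le n$. Then, for some $1\le u'\le u$, the graph $\Gamma$ contains a selector of rank $u'$ with at most $Ku'\log(2n/u)$ vertices.
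\end{lemma}

\begin{proof}
Let $r$ be a large absolute constant. Passing to a subgraph, we may assume that $\Gamma$ is $r$-regular, with parts $X,Y$ of size $m$. Let $\ell\ge3$ be the least odd integer with $(r-1)^{\ell-1}\ge5n/u$, so that $\ell=O(\log(2n/u))$. A cycle in $\Gamma$ is a selector of rank $1$: its inputs lie in $X$, its outputs lie in $Y$, and we use its two perfect matchings. So we may assume that $\Gamma$ has girth greater than $2\ell$. In particular, $m\ge r(r-1)^{\ell-1}$.

\smallskip
\emph{A subdivided cubic graph.} Put each vertex in $Z$ independently with probability $\rho=\frac1{10}(r-1)^{1-\ell}$, and let $\mu=\rho m\ge1$. Call a path of length $\ell$ \emph{active} if both its ends lie in $Z$. The expected number of active paths is $\rho^2mr(r-1)^{\ell-1}=\mu r/10$. Call an active path \emph{clean} if its interior avoids $Z$ and the interiors of all other active paths.

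Condition on a path $P$ being active. Its interior meets $Z$ with probability at most $\ell\rho$. The expected number of active paths that share an interior vertex but no end with $P$ is at most $\ell^2r(r-1)^{\ell-1}\rho^2=\ell^2r\rho/10$. If another path of length $\ell$ shares an end and an interior vertex with $P$, then by the girth condition it shares the edge of $P$ at that end, and its other end is not an end of $P$. The expected number of such active paths is at most $2(r-1)^{\ell-1}\rho=1/5$. As $r$ is large, $P$ is clean with probability at least $1/2$.

Let $\Lambda$ be the graph on $Z$ joining the two ends of each clean path. It is simple and bipartite, and has maximum degree at most $r$. We have $\E e(\Lambda)\ge\mu r/20$, $\E|Z|=2\mu$ and $\E|Z|^2\le6\mu^2$. So some outcome satisfies
\[
e(\Lambda)>\frac r{200}\left(|Z|+\frac{|Z|^2}\mu\right).
\]
Then $\Lambda$ has average degree at least $r/100\ge K_3\log r$, and $e(\Lambda)\le r|Z|/2$ gives $|Z|\le100\mu$. Hence $\Lambda$ has a $3$-regular subgraph $\Lambda'$ with $z\le50\mu\le u$ vertices on each side. Let $F\subseteq\Gamma$ be the union of the clean paths corresponding to the edges of $\Lambda'$, so that $|F|\le3z\ell$.

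\smallskip
\emph{Shattering.} View the perfect matchings of $\Lambda'$ as subsets of its $3z$ edges. Since
\[
\sum_{i\le z/100}\binom{3z}i\le(300e)^{z/100}<(3/e)^z,
\]
they shatter a set $E$ of $u'>z/100$ edges. Some perfect matching contains all of $E$, so $E$ is a matching and $u'\le z\le u$.

Each perfect matching of $\Lambda'$ gives a perfect matching of $F$. On the path $v_0v_1\dots v_\ell$ corresponding to an edge $e$, take $v_0v_1,v_2v_3,\dots$ if $e$ is in the matching, and $v_1v_2,v_3v_4,\dots$ otherwise. Let the inputs of $F$ be its vertices in $X$ and the outputs its vertices in $Y$. For each $e\in E$, label its path so that $v_0\in X$, and declare $v_1$ an exit with associated pair $\{v_0,v_2\}$. These pairs are disjoint, and shattering says that every choice from them is realised. Thus $F$ is a selector of rank $u'$ with at most $300u'\ell$ vertices.
\end{proof}

\subsection{Finding large routers in mild expanders}

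For the rest of the paper, let $\eps>0$ be a small absolute constant, let $K_0$ be large in terms of $\eps$, and let $C$ be large in terms of $K_0$. Implied constants do not depend on these three. We assume that $0<\gamma\le1$ and $n\ge d\ge C\gamma^{-5}\log^3(2/\gamma)$, and we set
\[
q=\eps\gamma,\qquad t=\lceil K_0\gamma^{-3}\log^2(2/\gamma)\rceil.
\]
As $d/\log d$ is increasing, we have
\begin{equation}\label{eq:par}
d/t\ge\sqrt C\,\gamma^{-2}\log d,\qquad t\le n^{2/3},\qquad\gamma^{-3}\le n^{3/5}.
\end{equation}

\begin{lemma}\label{lem:router}
Let $\Gamma$ be a bipartite graph with at most $n$ vertices and maximum degree at most $d$. Let $R_1,\dots,R_7,T,A,B$ be disjoint vertex sets with $|A|=|B|=k$, where $n/(2t)\le k\le n/t$. Suppose that
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item for each $j$, we have $|R_j|\ge qn/2$, the graph $\Gamma[R_j]$ has expansion $c_0\gamma qd$, and every vertex has between $0.3qd$ and $1.1qd$ neighbours in $R_j$;
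\item $|T|\ge q^2n/2$, and every vertex has between $0.3q^2d$ and $1.1q^2d$ neighbours in $T$ and at most $q^2d$ neighbours in $A\cup B$.
\end{enumerate}
Then the union of these sets contains an $(A,B)$-router with at most $\eps q^2n$ vertices.
\end{lemma}

\begin{proof}
We place all cycles and selectors in $T$, and all connections in the \emph{reservoirs} $R_j$. The counts below show that we never use more than $w:=\eps q^2n$ vertices, so we may assume this bound at each step.

Let $\Delta=1.1qd$ and $\beta=c_0\gamma/7$. Let $R_j'\subseteq R_j$ be the set given by Lemma~\ref{lem:prune} when $W$ is the set of used vertices of $R_j$. Initially $R_j'=R_j$, and we update $R_j'$ only when further vertices of $R_j$ are used. Call a vertex of $T\cup A\cup B$ \emph{$j$-good} if it has at least $\Delta/10$ neighbours in $R_j'$. Every vertex has at most $2.1q^2d\le\beta\Delta/40$ neighbours in $T\cup A\cup B$. By Lemma~\ref{lem:link}, any two disjoint sets of $s$ vertices that are all $j$-good can therefore be linked through $R_j'$, using $O(s\gamma^{-1}\log(2n/s))$ vertices. This does not affect $i$-goodness for $i\ne j$.

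A vertex of $T$ that is not $j$-good has at least $0.19qd$ neighbours in $R_j\setminus R_j'$. By (b), the number of such vertices is at most
\[
\frac{2w}\beta\cdot\frac{1.1q^2d}{0.19qd}\le w.
\]
Call a vertex of $T$ \emph{available} if it is unused and $j$-good for all $j$. At most $8w\le16\eps|T|$ vertices of $T$ are unavailable. So the available vertices always induce a graph of average degree at least $q^2d/4$, which by \eqref{eq:par} is enough for Lemma~\ref{lem:selector}. Let $K$ be the constant in that lemma, and let $c_1>0$ satisfy $2Kc_1(3+\log(1/c_1))\le1$ and $c_1\le1$.

\smallskip
\emph{Step 1: a router of logarithmic order.} Let $x_0=\lceil c_1^{-1}\log n\rceil$, which is at most $k$ by \eqref{eq:par}. A graph of average degree at least $6$ on at most $n$ vertices has a cycle of length $O(\log n)$. So we can greedily choose $x_0-1$ disjoint even cycles of length $O(\log n)$ in $T$. We wish to complete each to a comparator, and to join the output $v_m$ of each comparator after the first to the input $v_1$ of the previous one. By Lemmas~\ref{lem:extend} and~\ref{lem:comp}, this gives a router of order $x_0$ with inputs and exits in $T$. We must therefore join $O(\log^2n)$ prescribed disjoint pairs of vertices of $T$ by disjoint paths.

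We join one pair per round. Each vertex still waiting to be joined is attached by a path to a \emph{tip} in $T$, which is initially the vertex itself. At the start of each round, all tips are $1$-good and $j$-good, for some $j\in\{2,3\}$. Link the two tips of one pair through $R_1'$. Then choose as many available vertices as there are remaining tips, link the remaining tips to them through $R_j'$, and make them the new tips. Neither $R_1$ nor $R_{5-j}$ has been touched since the new tips were chosen, so they are $1$-good and $(5-j)$-good, and we can continue.

This step uses $O(\gamma^{-1}\log^5n)$ vertices in total, which is at most $w/2$ by \eqref{eq:par}.

\smallskip
\emph{Step 2: growing the router.} Suppose that we have a router of order $x$, where $x_0\le x<k$, with inputs and exits in $T$. Suppose also that its inputs are $j$-good for some $j\in\{4,5\}$. This holds after Step~1, as $R_4$ is untouched. Put $L=\log(2n/x)\geq 1$ and $u=\lfloor c_1x/L\rfloor\ge1$.

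Using Lemma~\ref{lem:selector}, take disjoint selectors on available vertices until their total rank is at least $u$. The total rank is then less than $2u$, so the number of vertices in their union is at most
\[
2Ku\log(2n/u)\le2Kc_1(3+\log(1/c_1))\,x\le x.
\]
Lower the rank of the union to $u^*=\min\{u,k-x\}$, and add single available vertices until its width is $x+u^*$. Link its $x$ outputs that are not exits to the inputs of the router through $R_j'$. By Lemma~\ref{lem:extend}, we obtain a router of order $x+u^*$. Its inputs and exits lie in $T$, and its inputs are $(9-j)$-good. We repeat until the order is $k$.

One round uses $O(\gamma^{-1}x\log(2n/x))$ vertices, and $O(\log(2^{i+2}n/k))$ rounds start with $2^{-i-1}k<x\le2^{-i}k$. The number of vertices used in Step~2 is thus
\[
O\Big(\gamma^{-1}\sum_{i\ge0}2^{-i}k\log^2(2^{i+2}n/k)\Big)=O\big(\gamma^{-1}k\log^2(4n/k)\big).
\]

\smallskip
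\emph{Step 3: attaching $A$ and $B$.} The reservoirs $R_6$ and $R_7$ are untouched. Link $A$ to the inputs through $R_6$, and the exits to $B$ through $R_7$. The result is an $(A,B)$-router. Steps~2 and~3 together use $O(\gamma^{-1}n\log^2(8t)/t)$ vertices. This is at most $w/2=\eps^3\gamma^2n/2$, as $K_0$ is large in terms of $\eps$.
\end{proof}

\section{Hall's condition from approximate fractional matchings}

If $G$ is close to bipartite, the graph between two random layers need not expand. It does, however, consist essentially of two expanders. The following criterion is designed for this situation.

\begin{lemma}\label{lem:hall}
Let $H$ be a bipartite graph with parts $U,V$ of equal size and non-negative edge weights $w$. Let $w(v)$ be the total weight at $v$. Put $\ex(v)=w(v)-1$ for $v\in U$ and $\ex(v)=1-w(v)$ for $v\in V$. Suppose that there are disjoint vertex sets $Q_1,Q_2$ such that $\ex$ vanishes outside $Q_1\cup Q_2$ and sums to zero on each $Q_j$. Suppose also that, for all $Z\subseteq Q_j$ with $|Z|\le|Q_j|/2$, the weight $w(Z,Q_j\setminus Z)$ between $Z$ and $Q_j\setminus Z$ is at least $\sum_{v\in Z}|\ex(v)|$. Then $H$ has a perfect matching.
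\end{lemma}

\begin{proof}
Let $U'\subseteq U$ and $Z=U'\cup N(U')$. No edge leaves $Z$ from $U'$, so
\[
|N(U')|-|U'|=w(Z,V(H)\setminus Z)+\sum_{v\in Z}\ex(v).
\]
The sums of $\ex$ over $Q_j\cap Z$ and $Q_j\setminus Z$ have the same absolute value. Applying the hypothesis to the smaller of these sets bounds this value by $w(Q_j\cap Z,Q_j\setminus Z)$. Hence the right-hand side above is non-negative, and Hall's theorem applies.
\end{proof}

\section{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ be a $d$-regular $\gamma$-expander on $n$ vertices. We will construct layers $L_1,\dots,L_t$, a router with exits $L_1$ and inputs $L_t$, and perfect matchings between consecutive layers.

\medskip
\noindent\textbf{Part 1: a bipartite expander.}
Let $(X,Y)$ be a maximum cut with $|X|\ge|Y|$. Call the edges within $X$ or within $Y$ \emph{inner}, and let $m=e(X)+e(Y)$ be their number. At least half of the edges leaving any set $Z$ belong to $G[X,Y]$, as otherwise moving each vertex of $Z$ to the other side would enlarge the cut. So $G[X,Y]$ has minimum degree at least $d/2$ and expansion $\gamma d/2$. Counting edges gives
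\[
n/3\le|Y|\le|X|\le2n/3,\qquad|X|-|Y|=2(e(X)-e(Y))/d.
\]
We define a matching $M$ in $G[X]$ and an exceptional set $E\supseteq V(M)$.

\emph{Case I: $m\ge\eps^4\gamma^2d^2$.} Let $M$ and $E$ be empty.

\emph{Case II: $m<\eps^4\gamma^2d^2$.} Here $s:=|X|-|Y|\le2\eps^2q^2d$. The graph $G[X]$ has at least $sd/2$ edges and maximum degree at most $d/2$. By Vizing's theorem it has a matching with at least $s-s/(d/2+1)>s-1$ edges. Let $M$ be a matching of exactly $s$ edges in $G[X]$. Let $E$ consist of $V(M)$ and all vertices in more than $\eps qd$ inner edges, so that $|E|\le3\eps qd$.

Let $\Gamma=G[X,Y]-E$. In both cases $\Gamma$ has expansion $\gamma d/2-|E|\ge\gamma d/4$, and every vertex of $G$ has at least $d/3$ neighbours in $V(\Gamma)$ on the opposite side of the cut. In Case~II, $\Gamma$ has minimum degree at least $(1-4\eps q)d$. Put $z=|X|-|Y|-|M|$, which is zero in Case~II.

\medskip
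\noindent\textbf{Part 2: a random partition.}
Independently give each vertex of $\Gamma$ a uniformly random \emph{row} in $[t]$ and, independently of its row, a \emph{type}. A vertex goes to each of $R_1,\dots,R_8$ with probability $q$ and to $T$ with probability $q^2$. It is a \emph{filler} vertex with probability $2q-q^2$ and a \emph{core} vertex with probability $1-10q$. Let $C_i$, $N_i$ and $F_i$ be the sets of core, non-core and filler vertices in row $i$. Put $p=(1-10q)/t$ and $D=pd$. In Case~I, also put
\[
\nu=pm/d,\qquad\theta=\eps^3\gamma\max\{1,\sqrt{D/\nu}\}.
\]
Since $\nu/D=m/d^2\ge\eps^4\gamma^2$, we have $\theta\le\eps$. Moreover $\theta^2\nu=\eps^6\gamma^2\max\{\nu,D\}\ge1$.

We claim that some outcome has the following properties.
\begin{enumerate}[label=(P\arabic*)]
\item Let $Q$ be any of the sets $R_j,T,C_i,N_i,F_i$, and let $p_Q$ be the probability that a vertex of $\Gamma$ lies in it. For every $v\in V(G)$ and $W\in\{X,Y\}$,
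\[
d_G(v,Q\cap W)=p_Q\big(d_G(v,W\setminus E)\pm\eta_Qd\big),
\]
where $\eta_Q=\eps q$ if $Q$ is some $C_i$, and $\eta_Q=1/100$ otherwise.
\item Each $\Gamma[R_j]$ has expansion $c_0\gamma qd$, and $\Gamma[C_i\cap X,C_j\cap Y]$ has expansion $c_0\gamma D$ whenever $|i-j|=1$.
\item In Case~I, $e_G(C_i\cap W,C_{i+1}\cap W)=2p^2e(W)\pm\theta p^2m$ for all $i<t$ and $W\in\{X,Y\}$.
\end{enumerate}
By Chernoff's bound and \eqref{eq:par}, for each $Q$ the failures of (P1) form a tame family of events of size $1$. Lemma~\ref{lem:sample} gives a tame family for each graph in (P2). For each instance of (P3), take the event from Lemma~\ref{lem:edges} with $J=G[W]$, and note that its degree condition follows from (P1). This event is determined by at most $2m$ vertices and has probability at most $4\exp(-\Omega(\eps^6\gamma^2D\max\{1,m/d^2\}))$. So it forms a tame family when given size $\lceil m/d^2\rceil$. There are $O(t)$ families in all, and Lemma~\ref{lem:lll} proves the claim.

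Fix such an outcome. By (P1), each vertex has between $0.3p_Qd$ and $1.1p_Qd$ neighbours in $Q$ in the graph $G[X,Y]$. Summing (P1) over $v$ gives
\begin{equation}\label{eq:sizes}
|Q\cap W|=p_Q\big(|W\setminus E|\pm\eta_Qn\big).
\end{equation}
In particular, $|R_j|\ge qn/2$, $|T|\ge q^2n/2$ and $|F_i\cap W|\ge qn/(2t)$.

\medskip
\noindent\textbf{Part 3: the router and the layers.}
Let $k$ be the largest even integer with $k\le(1-q^2)n/t$, and let $\xi=\lfloor k/2+z/(2t-2)\rfloor$. Choose $x_1,\dots,x_t\in\{\xi,\xi+1\}$ such that
\begin{equation}\label{eq:balance}
\sum_{i=1}^{t-1}(x_i+x_{i+1}-k)=z.
\end{equation}
This is possible because $x_1+2x_2+\dots+2x_{t-1}+x_t$ takes every integer value between its extremes. In Case~II all $x_i$ equal $k/2$. Let $y_i=k-x_i$. Layer $L_i$ will consist of $x_i$ \emph{$X$-pieces} and $y_i$ \emph{$Y$-pieces}, where a $W$-piece is a path in $G$, usually a single vertex, with both ends in $W$. It will contain each vertex of $C_i$ as a piece.

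We have $x_i=|X|/t+O(q^2n/t)$ and $y_i=|Y|/t+O(q^2n/t)$. By \eqref{eq:sizes}, the number of further $W$-pieces needed in $L_i$ is
\begin{equation}\label{eq:need}
10q|W|/t+O(\eps qn/t)\in[3qn/t,\,7qn/t].
\end{equation}
For each $W\in\{X,Y\}$, list the filler vertices of $W$ row by row, and complete $L_1$ and $L_t$ with vertices from the start of the list. This touches only the first $29$ rows. Every vertex has $O(d/t)\le q^2d$ neighbours in $L_1\cup L_t$ in $\Gamma$. So Lemma~\ref{lem:router} gives an $(L_t,L_1)$-router $S\subseteq\Gamma$ with $|S|\le\eps q^2n$ and $V(S)\subseteq L_1\cup L_t\cup T\cup R_1\cup\dots\cup R_7$.

We next deal with divisibility. The bipartite graph $S$ is covered by a linkage from $L_t$ to $L_1$, so it has $x_1+x_t-k$ more vertices in $X$ than in $Y$. By \eqref{eq:balance},
\begin{equation}\label{eq:outside}
|X\setminus V(S)|-|Y\setminus V(S)|-|M|=\sum_{i=2}^{t-1}(x_i-y_i).
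\end{equation}
The right-hand side is even, so we can write $n-|S|-|M|-(t-2)k=2r$ with $r$ an integer. Our choice of $k$ and \eqref{eq:par} give $0\le2r\le2q^2n$.

We absorb this surplus into one path, using the standard depth-first search argument (see~\cite{Kr}). Run the search in $\Gamma[R_8]$ until exactly $\lfloor|R_8|/2\rfloor$ vertices are finished. By (P2), the finished set has at least $c_0\gamma qn/5\ge2r+2$ external neighbours. All of them lie on the stack, which is a path. So $\Gamma[R_8]$ contains a path $P$ with $2r+1$ vertices and both ends in $X$.

Partition $V(G)\setminus V(S)$ into pieces, namely $P$, the edges of $M$, and single vertices. There are $(t-2)k$ pieces. By \eqref{eq:outside}, exactly $\sum_{i=2}^{t-1}x_i$ of them are $X$-pieces and $\sum_{i=2}^{t-1}y_i$ are $Y$-pieces. We distribute them among $L_2,\dots,L_{t-1}$ as follows. Put $C_i$ in $L_i$. Spread $P$ and the pieces contained in $E$ evenly, so that each layer receives at most $qd/t$ of them. For each $W$, list the remaining $W$-pieces row by row, cut the list into intervals of the lengths still needed, and add one interval to each layer.

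All but $29$ rows contribute at least $qn/(2t)$ filler vertices to each list, so by \eqref{eq:need} an interval meets at most $50$ rows. Applying (P1) to the sets $N_j$, we obtain the following for all $i\in[t]$.
\begin{equation}\label{eq:sparse}
\text{Every vertex has $O(qD)$ neighbours among the ends of the non-core pieces of $L_i$.}
\end{equation}

\medskip
\noindent\textbf{Part 4: the matchings.}
Orient each piece arbitrarily and fix $i<t$. Let $U$ be the set of last vertices of the pieces in $L_i$, and $V$ the set of first vertices of the pieces in $L_{i+1}$. We show that $G[U,V]$ has a perfect matching by applying Lemma~\ref{lem:hall} with
\[
Q_1=(C_i\cap X)\cup(C_{i+1}\cap Y),\qquad Q_2=(C_i\cap Y)\cup(C_{i+1}\cap X).
\]

Give weight $1/D$ to each edge of $\Gamma$ between $C_i$ and $C_{i+1}$. Let each non-core vertex of $U$ spread weight $1$ evenly over its edges to $C_{i+1}$ in $G[X,Y]$, of which there are at least $0.3D$. Do the same from $V$ to $C_i$. In Case~II, all other edges get weight zero.

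In Case~I we also use the inner edges between $C_i$ and $C_{i+1}$. Let $\nu_W=e_G(C_i\cap W,C_{i+1}\cap W)/D$. By (P3), $\nu\le\nu_X+\nu_Y\le3\nu$ and $\nu_X-\nu_Y=pz\pm2\theta\nu$. As $pz\le2\nu$, we also have
\[
x_i-y_{i+1}=\frac z{t-1}\pm2=pz+O(q\nu+1).
\]
Since $\theta\nu\ge1$, there is a real number $\alpha$ with $|\alpha|=O(\theta+q)<1$ such that
\begin{equation}\label{eq:alpha}
(1+\alpha)\nu_X-(1-\alpha)\nu_Y=x_i-y_{i+1}.
\end{equation}
Give these inner edges weight $(1+\alpha)/D$ in $X$ and $(1-\alpha)/D$ in $Y$. All other edges get weight zero.

In both cases $\ex$ vanishes outside $Q_1\cup Q_2$. Its sum over $Q_1$ thus equals its sum over $(U\cap X)\cup(V\cap Y)$. The edges of $G[X,Y]$ cancel in this sum, leaving the weight of the inner edges in $X$, minus that of the inner edges in $Y$, minus $x_i-y_{i+1}$. This is zero by \eqref{eq:alpha} in Case~I, and because $x_i=y_{i+1}$ in Case~II. As $|U|=|V|$, the sum over $Q_2$ is zero as well.

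Now let $Z\subseteq Q_j$ with $|Z|\le|Q_j|/2$. By (P2), $w(Z,Q_j\setminus Z)\ge c_0\gamma|Z|$. If $|Z|\le D/10$, then each vertex of $Z$ has at least $D/5$ neighbours in $Q_j\setminus Z$ in $\Gamma$, so this weight is also at least $|Z|/5$. In either case,
\begin{equation}\label{eq:cut}
w(Z,Q_j\setminus Z)=\Omega\big(\gamma|Z|+\min\{|Z|,\gamma D\}\big).
\end{equation}

It remains to bound the excess on $Z$. In Case~II, (P1), \eqref{eq:sparse} and the minimum degree of $\Gamma$ give $|\ex(v)|=O(q)$ for every $v$. In Case~I the same bound holds up to an additional term $|\alpha|\iota(v)$, where $D\iota(v)$ is the number of inner edges between $C_i$ and $C_{i+1}$ at $v$. We have $\iota(v)\le1$ and $\sum_v\iota(v)\le6\nu$, so these terms contribute $O(q|Z|+\theta\min\{|Z|,\nu\})$ over $Z$. If $\nu\ge D$ then $\theta\le\eps\gamma$. If $\nu<D$ then $\theta\le\eps$ and $\theta\nu\le\eps\gamma D$. So in all cases
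\[
\sum_{v\in Z}|\ex(v)|=O(\eps)\cdot\big(\gamma|Z|+\min\{|Z|,\gamma D\}\big).
\]
As $\eps$ is small, comparing with \eqref{eq:cut} verifies the last hypothesis of Lemma~\ref{lem:hall}.

The $t-1$ perfect matchings, together with the pieces, form a linkage from $L_1$ to $L_t$ whose interior vertices are exactly those outside $S$. The router $S$ closes this linkage into a Hamilton cycle of $G$.
\end{proof}

\end{document}
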